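\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title{Diophantine equations with moderately large singular loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\meas}{meas}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
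\newcommand{\cM}{\mathcal{M}}
\newcommand{\epsi}{\varepsilon}
\newcommand{\lap}{\lessapprox}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem*{notation*}{Notation}

\begin{document}
\maketitle

\section{Introduction}

Let $\f=(f_1,\dotsc,f_r)$ be a system of polynomials in $\ZZ[x_1,\dotsc,x_n]$, each of degree at least $2$. Write $D$ for the largest of the degrees, $\cD$ for their sum, and $N(\f,B)$ for the number of zeros of $\f$ in $\ZZ^n\cap[-B,B]^n$. We shall say that $\f$ \emph{satisfies the Hardy--Littlewood formula} if
\begin{equation}\label{eq:HL}
N(\f,B)=\mathfrak{c}\,B^{n-\cD}+O_\f(B^{n-\cD-\delta})
\end{equation}
for some $\mathfrak{c}\geq0$ and $\delta>0$, and if moreover $\mathfrak{c}$ is the product of the local densities, and is positive, whenever $\f$ has a non-singular zero in every $\ZZ_p^n$ and its leading forms have a non-singular real zero. Our aim is to find out how singular such a system is allowed to be.

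For polynomials of equal degree, Birch \cite{Birch} proved \eqref{eq:HL} when the singular locus has codimension $\gg_D r^2$. Schmidt \cite{Schmidt} and Browning and Heath-Brown \cite{BHB} treated differing degrees. Rydin Myerson \cite{RM1,RM2,RM3} replaced $r^2$ by $r$ for systems of quadratic forms, of cubic forms, and of generic forms of one higher degree (see also \cite{KY}). Using iterated $q$-van der Corput differencing, Marmon \cite{Marmon} obtained upper bounds for all non-singular systems in $\gg_D r$ variables. He left two problems open. One is to reach the exponent $n-\cD$ when the degrees differ. The other is to iterate a differencing process of Salberger, used in \cite{Marmon10}, in which equations are retained from one step to the next.

In all of these results, the equations of highest degree must be non-singular in a codimension that grows with the total number of equations. We shall remove this requirement, by means of a differencing process that retains the equations of lower degree throughout.

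\begin{notation*}
Suppose that a cone $V\subseteq\Aff^N$ is given by a specified list of $R$ forms. Then $\Sing V$ denotes the set of points of $V$ where their gradients are linearly dependent, and for $Z\subseteq V$ we put
\[
\codim(Z,V):=N-R-\dim Z,
\]
with the value $\infty$ if $Z$ is empty. This is the usual codimension if $V$ is a complete intersection.

Let $\f_d$ consist of the $r_d$ polynomials of degree $d$ in $\f$, so that $r_1=0$, and let $\F_d$ consist of their leading forms. Let $X_d\subseteq\Aff^n_\CC$ be given by $\F_2,\dotsc,\F_d$, with $X_1=\Aff^n_\CC$, and put
\[
c_d:=\codim(\Sing X_d,X_d).
\]
\end{notation*}

We begin with two special cases of the main theorem.

\begin{thm}\label{thm:tower}
There is a constant $\kappa=\kappa(D)$ such that $\f$ satisfies the Hardy--Littlewood formula whenever
\[
c_d\geq\kappa r_d\qquad(2\leq d\leq D).
\]
\end{thm}

Thus the condition at each degree involves only the number of equations of that degree. For example, let $V\subset\mathbb{P}^{n-1}_\QQ$ be a non-singular complete intersection of $R$ forms of degree less than $D$, where $n\geq(\kappa+1)R$. Then the formula holds for every section of $V$ by a hypersurface of degree $D$ whose singular locus has codimension at least $\kappa$ in the section, however large $R$ may be. The corresponding hypothesis in \cite{BHB} asks for a codimension exceeding $2^{D-1}\cD$. For the non-singular systems of \cite{Marmon}, the theorem applies as soon as $n\geq(\kappa+1)r$.

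Hypotheses of this relative kind were introduced by Lampert and Ziegler \cite{LZ}. They counted points on such towers over finite fields, and showed that an arbitrary system can be replaced by a suitable tower at polynomial cost; see also \cite{LSZ}. Theorem \ref{thm:tower} is an analogue of their counting theorem over $\ZZ$, with linear bounds.

Even for polynomials of a single degree, the hypothesis need not depend on $r$.

\begin{thm}\label{thm:same}
There is a constant $\kappa'=\kappa'(D)$ with the following property. Let all the $f_i$ have degree $D$. Suppose that for no $s\geq1$ is there an $s$-dimensional subspace $U\subseteq\CC^r$ such that the forms $\bb\cdot\F_D$, $\bb\in U$, lie in an ideal generated by at most $\kappa's(\log3s)^2$ complex forms of degrees between $1$ and $D-1$. Then $\f$ satisfies the Hardy--Littlewood formula.
\end{thm}

Schmidt's criterion \cite{Schmidt}, which is formulated over $\QQ$, requires each single form in the pencil to need $\gg_Dr^2$ generators. Here a bounded number suffices for single forms.

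\begin{rem}
Both theorems are close to best possible for fixed $D$. The linear growth in Theorem \ref{thm:tower} is needed, since \eqref{eq:HL} fails for forms in fewer than $\cD$ variables. In Theorem \ref{thm:same}, only the factor $\kappa'(\log3s)^2$ is in question. Indeed, suppose that $s$ of the $f_i$ lie in the ideal $\langle x_1,\dotsc,x_s\rangle$, while the others involve separate variables and have the expected number of zeros. Then $N(\f,B)\gg B^{n-\cD+(D-1)s}$.
\end{rem}

To state the general result, for $\bb\in\CC^{r_d}$ let $\Crit(\bb)$ be the set of points of $X_{d-1}$ where the gradients of $\bb\cdot\F_d$ and of the forms defining $X_{d-1}$ are linearly dependent. We define the \emph{relative rank}
\[
\rk(\bb):=\codim(\Crit(\bb),X_{d-1}).
\]
For $1\leq s\leq r_d$, let $\rho_{d,s}$ be the least integer $\rho$ such that the closed cone $\{\bb;\ \rk(\bb)\leq\rho\}$ has dimension at least $s$.

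\begin{thm}\label{thm:main}
There is a constant $\kappa=\kappa(D)$ such that $\f$ satisfies the Hardy--Littlewood formula whenever
\begin{equation}\label{eq:hyp}
c_d\geq\kappa r_d\quad(2\leq d<D),\qquad \rho_{D,1}>0,\qquad\sum_{s=1}^{r_D}\frac1{\rho_{D,s}}\leq\frac1\kappa .
\end{equation}
\end{thm}

Adding one homogeneous equation lowers the dimension of a closed cone by at most one. Therefore
\begin{equation}\label{eq:monotone}
c_d\leq\rk(\bb)\leq c_{d-1}\qquad(\mathbf{0}\neq\bb\in\CC^{r_d}).
\end{equation}
In particular the sequence $c_d$ is non-increasing, and Theorem \ref{thm:main} contains Theorem \ref{thm:tower}. Moreover, \eqref{eq:hyp} implies that all the $\rho_{d,s}$ are positive and that
\begin{equation}\label{eq:harmonic}
\sum_{s=1}^{r_d}\rho_{d,s}^{-1}\leq\kappa^{-1}\qquad(2\leq d\leq D).
\end{equation}

Retaining equations while differencing produces systems in several vector variables. We now introduce a class of such systems that is large enough for an induction.

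\begin{notation*}
A \emph{configuration} of complexity $m$ is a tuple $Y$ of at most $m$ variables $\yy$, each ranging over $\ZZ^n$. Every variable has a \emph{label} $\iota_\yy\in\{0,1\}$ and a \emph{type}, and every type $v$ has a \emph{size} $H_v\in[B,B^m]$. We write $H_\yy$ for the size of the type of $\yy$. With $w(\xx)=\exp(-\pi\,\xx\cdot\xx)$, we put
\[
\EE\,\phi:=\sum_Y\phi(Y)\prod_\yy H_\yy^{-n}w(\yy/H_\yy).
\]
Let $\sigma=\prod\yy^{\sigma_\yy}$ be a formal monomial of degree $d$ in the variables, where $1\leq d\leq D$. Its type is the monomial obtained on replacing each variable by its type. The type of a term of a polynomial in the coordinates of $Y$ is defined in the same way. Let $\tilde\f_d(x_0,\xx)$ be the homogenization of $\f_d$. We let $\f_\sigma(Y)\in\ZZ^{r_d}$ be the coefficient of $\prod t_\yy^{\sigma_\yy}$ in $\tilde\f_d\big(\sum_\yy t_\yy(\iota_\yy,\yy)\big)$, and write $\F_\sigma$ for it when all labels are $0$. We put $N_\sigma:=\prod_\yy H_\yy^{\sigma_\yy r_d}$.

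A \emph{weight} on a set $\cM$ of such monomials is a function
\[
\nu(Y)=\prod_{\sigma\in\cM}N_\sigma\,[\f_\sigma(Y)=\ba_\sigma],
\]
where the $\ba_\sigma$ are arbitrary integer vectors and $[\,\cdot\,]$ is the indicator function. A \emph{shape} is a finite set $\cK$ of monomials in the types, of degrees between $1$ and $D$, that contains all non-constant divisors of its members. A \emph{$\cK$-weight} is a weight on the set of all $\sigma$ whose type lies in $\cK$.

We write $e(t)=\exp(2\pi it)$. The notation $U\lap V$ means that $U\ll B^\epsi V+B^{-A}$ for all $\epsi,A>0$. Implied constants may depend on $\f$, $m$, $\epsi$ and $A$, but not on the sizes, the $\ba_\sigma$, or the coefficients of any phase. The letter $C$ denotes positive constants that depend \emph{only on $D$ and $m$}.
\end{notation*}

Theorem \ref{thm:main} rests on the following mean value estimate.

\begin{prop}\label{prop:heart}
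Let $\cK$ be a shape, and assume \eqref{eq:hyp} with $\kappa$ large enough in terms of $D$, $\cK$ and $m$. Then the following hold in every configuration of complexity $m$.
\begin{itemize}
\item[(i)] We have $\EE\,\nu\lap1$ for every $\cK$-weight $\nu$.
\item[(ii)] Let $\mu\in\cK$ be maximal under divisibility, let $\nu$ be a $(\cK\setminus\{\mu\})$-weight, and let $P(Y)$ be a real polynomial with no term of type divisible by $\mu$. Then
\[
\Big(\prod_\sigma N_\sigma\Big)\int\Big|\EE\,\nu\,e\Big(\sum_\sigma\alpha_\sigma\cdot\f_\sigma+P\Big)\Big|^{1/4}d\alpha\lap1,
\]
where $\sigma$ runs over the monomials of type $\mu$, and each $\alpha_\sigma$ runs over $[0,1]^{r_{\deg\mu}}$.
\end{itemize}
\end{prop}

The proof uses Cauchy's inequality with sparse majorants, as in the work of Green and Tao \cite{GT} and of Conlon, Fox and Zhao \cite{CFZ}. Since the exponent in (ii) is less than $1$, we can then discard the equations that are no longer needed while keeping a fixed power of any saving. This leaves a multilinear sum. We treat it one prime at a time, in the manner of the $q$-van der Corput method of Heath-Brown \cite{HB} and Marmon \cite{Marmon}. The idea of bounding a set of large values through the differences of its elements is taken from Rydin Myerson \cite{RM1}.

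Section \ref{sec:prelim} contains the geometric input. Proposition \ref{prop:heart} is proved in Section \ref{sec:heart}, and the theorems in Section \ref{sec:main}.

\section{Preliminary considerations}\label{sec:prelim}

In the next two lemmas, $\F_2,\dotsc,\F_j$ are arbitrary complex forms, with $j\leq D$, such that $c_d\geq\kappa r_d$ for all $d\leq j$. We take $\kappa$ large in terms of $D$ and $m$. For a set $\cM$ of monomials in $m$ variables, $V(\cM)$ denotes the cone given by the $\F_\sigma$, $\sigma\in\cM$.

\begin{lemma}\label{lem:frames}
If the members of $\cM$ have degree at most $d\leq j$, then
\[
\codim(\Sing V(\cM),V(\cM))\geq c_d/3 .
\]
\end{lemma}

\begin{proof}
Enlarging $\cM$ cannot increase the left hand side, for the same reason as in \eqref{eq:monotone}. We may therefore suppose that $m\geq2$ and that $\cM$ consists of all monomials of degree at most $d$ in $\yy_1,\dotsc,\yy_m$. Write $V_d=V(\cM)$. Let $\Theta_d\subseteq V_d$ be the locus where the gradients with respect to $(\yy_2,\dotsc,\yy_m)$ of the forms $\F_\sigma$, with $\sigma$ not a power of $\yy_1$, are linearly dependent. Put $\vartheta_d=\codim(\Theta_d,V_d)$, so that $\vartheta_1=\infty$.

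Outside $\Theta_d$, the fibres of $Y\mapsto\yy_1$ have the expected dimension. Hence, for closed $Z\subseteq X_d$,
\begin{equation}\label{eq:pullback}
\codim(\{Y\in V_d;\ \yy_1\in Z\},V_d)\geq\min\{\vartheta_d,\codim(Z,X_d)\}.
\end{equation}
A singular point of $V_d$ either lies in $\Theta_d$ or has $\yy_1\in\Sing X_d$. So it is enough to show that $\vartheta_d\geq c_d/3$. Since $\kappa r_d\leq c_d\leq c_{d-1}$, this follows by induction from the inequality
\begin{equation}\label{eq:theta-step}
\vartheta_d\geq\min\{\vartheta_{d-1},c_d/2\}-Cr_d .
\end{equation}

In proving \eqref{eq:theta-step} we may assume that $r_d\geq1$. Let $\lambda=(\lambda_\sigma)$ be a non-zero tuple of vectors in $\CC^{r_d}$, indexed by the monomials $\sigma\neq\yy_1^d$ of degree $d$, and put $G_\lambda=\sum\lambda_\sigma\cdot\F_\sigma$. Define $\Theta(\lambda)\subseteq V_{d-1}$ in the same way as $\Theta_{d-1}$, but with the gradient of $G_\lambda$ added to the list. The sets $\Theta(\lambda)$ cover $\Theta_d$. The tuple $\lambda$ has at most $Cr_d$ coordinates, and $V_d$ has at most $Cr_d$ more equations than $V_{d-1}$. It therefore suffices to prove that
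\begin{equation}\label{eq:theta-lambda}
\codim(\Theta(\lambda),V_{d-1})\geq\min\{\vartheta_{d-1},c_d/2\}-1 .
\end{equation}

We first degenerate $\lambda$. The vector polynomial $\phi(u)=\sum_\sigma\binom d\sigma u^\sigma\lambda_\sigma$ is not constant on the hyperplane $u_1=1$. After renumbering, there is a point $u$ with $u_1=1$ at which $\bb:=d^{-1}\partial\phi/\partial u_2\neq\mathbf{0}$. For $\epsi\neq0$, consider the substitution
\[
\yy_2\mapsto u_2\yy_1+\epsi\yy_2,\qquad\yy_i\mapsto u_i\yy_1+\epsi^2\yy_i\quad(i\geq3).
\]
It fixes $\yy_1$ and acts invertibly on the equations of $V_{d-1}$. It transforms $G_\lambda$ into the sum of a function of $\yy_1$ and a form $\epsi G_{\lambda(\epsi)}$. As $\epsi\to0$ we have $\lambda(\epsi)\to\lambda(0)$, where
\[
G_{\lambda(0)}=\yy_2\cdot\nabla(\bb\cdot\F_d)(\yy_1).
\]
Dimension is upper semicontinuous in a closed family of cones, so we may assume that $\lambda=\lambda(0)$.

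By \eqref{eq:pullback} and \eqref{eq:monotone}, the part of $\Theta(\lambda)$ where $\yy_1\in\Crit(\bb)$ satisfies \eqref{eq:theta-lambda}. Now fix $\yy_1=\xx\in X_{d-1}\setminus\Crit(\bb)$. We claim that the fibres over $\xx$ satisfy
\begin{equation}\label{eq:zak}
\dim\Theta(\lambda)_\xx\leq\max\{\dim(\Theta_{d-1})_\xx,0\}+1 .
\end{equation}
This is the usual argument for hyperplane sections of a complete intersection (\emph{cf.} \cite[\S7]{FL}). The fibre of $V_{d-1}$ is given by forms $P_i$ of positive degree in $(\yy_2,\dotsc,\yy_m)$, and $G_\lambda$ becomes a linear form. If \eqref{eq:zak} failed, the projectivization of $\Theta(\lambda)_\xx$ would contain a complete integral curve along which the $\nabla P_i$ are independent. On this curve $\nabla G_\lambda=\sum a_i\nabla P_i$, where $a_i$ is a section of $\mathcal{O}(1-\deg P_i)$. Thus $a_i=0$ unless $P_i$ is linear. The linear $P_i$ are the forms $\yy_l\cdot\nabla F(\xx)$, where $F$ is an equation of $X_{d-1}$. Hence $\xx\in\Crit(\bb)$, a contradiction.

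By \eqref{eq:zak}, the remaining part of $\Theta(\lambda)$ has dimension at most $\max\{\dim\Theta_{d-1},n\}+1$. We have $n\geq c_d$, and $n\geq\kappa r_i$ for all $i$. So $V_{d-1}\subseteq\Aff^{mn}$ has at most $n/2$ equations, and \eqref{eq:theta-lambda} follows.
\end{proof}

\begin{lemma}\label{lem:lastvariable}
Let $\cM$ consist of squarefree monomials of degree at most $j$ in the variables $(Y',\uu)$, and let $\cM'$ consist of those that do not involve $\uu$. Regard $V(\cM')$ as a cone in $Y'$. For $d\leq j$, let $Z_d\subseteq V(\cM')$ be the locus where the components of the $\F_\sigma$ with $\sigma\in\cM\setminus\cM'$ and $\deg\sigma\leq d$ are dependent as linear forms in $\uu$. Then
\[
\codim(Z_d,V(\cM'))\geq c_d/7 .
\]
\end{lemma}

\begin{proof}
There are at most $Cc_d/\kappa$ equations of degree exceeding $d$. So it is enough to prove the bound $c_d/6$ when there are none.

Write the equations involving $\uu$ as $J(Y')\uu=\mathbf{0}$. Let $Z$ be a component of $Z_d$, of codimension $c$. If $Z\subseteq\Sing V(\cM')$, then Lemma \ref{lem:frames} gives $c\geq c_d/3$. Otherwise there is a dense open subset of $Z$ on which both $Z$ and $V(\cM')$ are smooth, and on which there is a nowhere vanishing regular row vector $\lambda(Y')$ with $\lambda J=0$.

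Differentiating this identity along a tangent vector $t$ of $Z$, we get $\lambda(\partial_tJ)\uu=0$ for every $\uu\in\ker J$. By imposing at most $c$ further linear conditions on $\uu$, we can ensure the same for all tangent vectors $t$ of $V(\cM')$. Then $(Y',\uu)\in\Sing V(\cM)$. Thus $\Sing V(\cM)$ has codimension at most $2c$, and $2c\geq c_d/3$ by Lemma \ref{lem:frames}.
\end{proof}

For forms over $\ZZ$, these dimension bounds remain true modulo all large primes. We shall combine them with the following standard fact (see \cite[Lemma 2.5]{Marmon}). If the leading forms of a system of bounded size and degree define a cone of dimension $k$ over $\overline{\FF}_p$, then the system has $O(p^k)$ zeros over $\FF_p$.

Finally, we need some properties of Gaussian sums, familiar from \cite{Ban}. For a lattice $\Lambda\subseteq\ZZ^n$ of rank $k$, put
\[
\theta_\Lambda(\xi;H):=\sum_{\yy\in\Lambda}w(\yy/H)e(\xi\cdot\yy).
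\]
Note that $\theta_{l\Lambda}(\xi;H)=\theta_\Lambda(l\xi;H/l)$ for any positive integer $l$.

\begin{lemma}\label{lem:gauss}
We have $0\leq\theta_\Lambda(\xi;H)\leq\theta_\Lambda(0;H)$. The corresponding sum over any coset of $\Lambda$ has modulus at most $\theta_\Lambda(\xi;H)$. If $l$ is an integer with $1\leq l\leq L$, then
\[
\theta_\Lambda(\xi;H)\leq L^k\theta_\Lambda(l\xi;H/L).
\]
\end{lemma}

\begin{proof}
We may project $\xi$ to the span of $\Lambda$. Poisson summation gives
\[
\theta_\Lambda(\xi;H)=\frac{H^k}{\det\Lambda}\sum_{\zz\in\Lambda^*}w(H(\xi-\zz)),
\]
and passing to a coset multiplies the terms by factors of modulus at most $1$. This proves the first two assertions, and shows that $H^{-k}\theta_\Lambda(\xi;H)$ is non-increasing in $H$. The last assertion follows, since $\Lambda$ is a union of $l^k$ cosets of $l\Lambda$.
\end{proof}

\section{Proof of Proposition \ref{prop:heart}}\label{sec:heart}

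We use induction on the largest degree occurring in $\cK$ and, for a given degree, on $\#\cK$. The empty shape is trivial. At each stage the result is proved for all $m$. The proof for a given $m$ appeals to finitely many earlier shapes, in configurations whose complexity is bounded in terms of $D$ and $m$. We always take $\kappa$ large enough for these appeals. When a configuration is enlarged in this way, we keep the letter $m$ for its complexity.

Call a shape \emph{good} if the proposition holds for it and for all shapes contained in it. Fix $j$ with $2\leq j\leq D$ and $r_j\geq1$, and assume that all shapes of degree less than $j$ are good. Let $\Gamma(\xx_1,\dotsc,\xx_j)$ be the coefficient of $t_1\dotsm t_j$ in $\F_j(\sum t_l\xx_l)$.

One remark will be used repeatedly. A weight can be \emph{completed} to a larger set of monomials by summing over the values $\ba_\sigma$ of the additional $\f_\sigma$. Up to a negligible error, each $\ba_\sigma$ takes $\lap N_\sigma$ values. So the original weight is a positive combination, of total mass $\lap1$, of weights on the larger set. In particular, (i) extends to weights that involve only some of the monomials with type in $\cK$.

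Let $\mu=v_1\dotsm v_j$ be a monomial in the types, repetitions being allowed. Suppose that the configuration contains distinct marked variables $\xx_1,\dotsc,\xx_j$, of types $v_1,\dotsc,v_j$ and label $0$. A \emph{cylinder function} is a product $g=g_1\dotsm g_j$, where $|g_l|\leq1$ and $g_l(Y)$ does not depend on $\xx_l$. For a shape $\cL$ and $\beta\in\RR^{r_j}$, put
\[
W_\cL(\beta):=\sup_{\nu,g}\big|\EE\,\nu\,g\,e(\beta\cdot\Gamma(\xx_1,\dotsc,\xx_j))\big|,
\]
the supremum being over all $\cL$-weights and cylinder functions.

\begin{lemma}\label{lem:split}
Let $\nu$ be an $\cL$-weight on a configuration $Y$. Adjoin new marked variables $\xx_1,\dotsc,\xx_j$, and let $Y^+$ be obtained from $Y$ by adding each $\xx_l$ to some of the variables of type $v_l$. Suppose that $\Psi$ is a real polynomial for which $e(\Psi(Y^+)-\beta\cdot\Gamma(\xx_1,\dotsc,\xx_j))$ is a cylinder function. Then
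\[
|\EE\,\nu\,e(\Psi)|\lap W_\cL(\beta),
\]
where on the right all sizes have been multiplied by a constant $C$.
\end{lemma}

\begin{proof}
Substitute $Y^+$ for $Y$ in the sum, and average over the $\xx_l$. The resulting Gaussian factor is the standard one for the sizes $CH_v$, multiplied by a further positive definite Gaussian. The latter is an average of linear phases, and these are cylinder functions because $j\geq2$.

Next, $\f_\sigma(Y^+)-\f_\sigma(Y)$ is an integer combination of polynomials $\f_{\sigma'}$, where $\sigma'$ has the same type as $\sigma$ and involves a marked variable. Summing over the values of all these $\f_{\sigma'}$, as in a completion, expresses $\nu(Y^+)$ as a combination of $\cL$-weights of total mass $\lap1$.
\end{proof}

The next lemma is the differencing step.

\begin{lemma}\label{lem:cauchy}
Suppose that $\cL$ is good. Adjoin a copy $\xx_l'$ of each $\xx_l$, of the same type and label, and put $\Phi:=\Gamma(\xx_1-\xx_1',\dotsc,\xx_j-\xx_j')$. Then
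\[
W_\cL(\beta)^{2^j}\lap\sup_\nu|\EE\,\nu\,e(\beta\cdot\Phi)|,
\]
where $\nu$ runs over the $\cL$-weights on the enlarged configuration.
\end{lemma}

\begin{proof}
Write $\nu=\nu'\nu''$, where $\nu''$ collects the monomials involving $\xx_1$. Cauchy's inequality gives
\[
|\EE\,\nu g\,e(\beta\cdot\Gamma)|^2\ll(\EE\,\nu')\;\EE\Big(\nu'\,\big|\EE_{\xx_1}\nu''g_2\dotsm g_j\,e(\beta\cdot\Gamma)\big|^2\Big),
\]
and $\EE\,\nu'\lap1$. On expanding the square, we obtain the weight $\nu'\nu''(\xx_1)\nu''(\xx_1')$ and the phase $\beta\cdot\Gamma(\xx_1-\xx_1',\xx_2,\dotsc,\xx_j)$. For each $l\geq2$ there is also a bounded factor independent of $\xx_l$. We repeat the argument with $\xx_2,\dotsc,\xx_j$, and complete the final weight.
\end{proof}

We shall reduce every $W_\cL$ to a sum of the following kind. Take a configuration with types $1,\dotsc,j$ and all labels $0$, containing variables $\xx_l,\xx_l'$ of each type $l$. Let $\partial$ be the shape of all squarefree monomials of degree less than $j$ in these types, and let $\nu_0$ be the $\partial$-weight with all $\ba_\sigma=\mathbf{0}$. We call
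\[
T(\beta):=\EE\,\nu_0\,e(\beta\cdot\Phi)
\]
a \emph{model sum}.

Given a type $v$, let $Y'$ denote the variables of the other types. For fixed $Y'$, a $\partial$-weight imposes on each variable $\yy$ of type $v$ a linear system $J(Y')\yy=\ba$. The matrix $J$, with $R$ rows say, is the same for all these variables. Let $\Lambda=\Lambda(Y')$ be its integer kernel. Since $\beta\cdot\Phi=\xi(Y')\cdot(\xx_v-\xx_v')$, the sum over the variables of type $v$ in $T(\beta)$ is a product of factors $\theta_\Lambda(\xi;H_v)$ and $\theta_\Lambda(0;H_v)$. Hence $0\leq T(\beta)\leq T(0)\lap1$. For a general $\partial$-weight $\nu$ we have sums over cosets of $\Lambda$ instead. Applying Lemma \ref{lem:gauss} for $v=1,\dotsc,j$ in turn, we get
\begin{equation}\label{eq:homogenize}
|\EE\,\nu\,e(\beta\cdot\Phi)|\leq T(\beta).
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $\cL$ be a good shape that contains all non-constant proper divisors of $\mu$, and no multiple of $\mu$. Then there is a model sum $T$, with sizes $H_{v_1},\dotsc,H_{v_j}$, such that $W_\cL(\beta)^C\lap T(\beta)$ for all $\beta$.
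\end{lemma}

\begin{proof}
If some member of $\cL$ does not divide $\mu$, then some maximal member $\tau$ does not. Apply Lemma \ref{lem:cauchy}, and detect the equations of type $\tau$ by integration. This gives
\[
|\EE\,\nu\,e(\beta\cdot\Phi)|\leq\Big(\prod_\sigma N_\sigma\Big)\int|G(\gamma)|\,d\gamma,\qquad G(\gamma)=\EE\,\nu'e\Big(\beta\cdot\Phi+\sum_\sigma\gamma_\sigma\cdot\f_\sigma\Big),
\]
where $\sigma$ has type $\tau$ and $\nu'$ is an $(\cL\setminus\{\tau\})$-weight.

Since $\mu\nmid\tau$, the only part of the phase that involves all of $\xx_1,\dotsc,\xx_j$ is $\beta\cdot\Gamma(\xx_1,\dotsc,\xx_j)$. Thus $|G(\gamma)|\leq W_{\cL\setminus\{\tau\}}(\beta)$. Since $\tau\nmid\mu$, part (ii) for $\cL$ and $\tau$ applies with $P=\beta\cdot\Phi$. Writing $|G|=|G|^{3/4}|G|^{1/4}$, we conclude that
\begin{equation}\label{eq:remove}
W_\cL(\beta)^{2^j}\lap W_{\cL\setminus\{\tau\}}(\beta)^{3/4}.
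\end{equation}
By iterating \eqref{eq:remove}, we reduce to the case where $\cL$ consists of the non-constant proper divisors of $\mu$.

Now give every variable a type of its own. The monomials occurring in the weight then form a shape of degree less than $j$, which is good, and $\mu$ becomes the product of the types of $\xx_1,\dotsc,\xx_j$. By iterating \eqref{eq:remove} again, we reduce this shape to $\partial$. After one more application of Lemma \ref{lem:cauchy}, the variables of all other types no longer occur in the summand, and \eqref{eq:homogenize} applies.
\end{proof}

It remains to study model sums, so all labels are $0$ until further notice. We first show that a weight cannot concentrate on a small set modulo a prime.

\begin{lemma}\label{lem:modp}
Let $\nu$ be a weight on a set of squarefree monomials of degree less than $j$. Let $Y'=(\yy_1,\dotsc,\yy_t)$ be some of the variables, and let $R'$ be the number of scalar equations in $\nu$ whose monomials involve only these. If $p\leq B^{1/2}$ is prime and $Z\subseteq\FF_p^{nt}$ has $O(p^{nt-R'-c})$ elements, then
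\[
\EE\,\nu\,[Y'\bmod p\in Z]\lap p^{-c/(2t)}.
\]
\end{lemma}

\begin{proof}
Let $R_i$ be the number of these $R'$ equations whose last variable is $\yy_i$. Choose $A_i\asymp p^{n-R_i-c/t}$ with $\#Z\leq A_1\dotsm A_t$. Discard the points of $Z$ whose fibre over $(\yy_1,\dotsc,\yy_{t-1})$ has at most $A_t$ elements. The others project to a set of at most $A_1\dotsm A_{t-1}$ points. Continuing, we obtain sets $Z_i\subseteq\FF_p^{ni}$, whose fibres over $(\yy_1,\dotsc,\yy_{i-1})$ have at most $A_i$ elements, such that every point of $Z$ projects into some $Z_i$.

Fix $i$, and write $\nu=\nu'\nu''$, where $\nu'$ collects the monomials in $\yy_1,\dotsc,\yy_i$. Let $\EE''$ denote the average over the other variables. Then
\[
(\EE\,\nu1_{Z_i})^2\ll\EE(\nu'1_{Z_i})\;\EE\big(\nu'(\EE''\nu'')^2\big).
\]
The last factor is the average of a weight on a larger configuration, so it is $\lap1$.

In the first factor, fix $\yy_1,\dotsc,\yy_{i-1}$, and let $\Lambda$ be the integer kernel of the linear system for $\yy_i$. Then $\yy_i$ lies in at most $A_i$ cosets of $p\Lambda$, each of which contributes at most $\theta_\Lambda(0;H_{\yy_i}/p)$. Give $\yy_i$ a type of its own, of size $H_{\yy_i}/p$. This multiplies the normalizing factors by $p^{n-R_i}$. By (i), with $B^{1/2}$ in place of $B$, we get $\EE(\nu'1_{Z_i})\lap A_ip^{R_i-n}\ll p^{-c/t}$.
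\end{proof}

Return to a model configuration and a type $v$. For a prime $p\leq B^{1/2}$, let $h=h(Y')$ be $R$ minus the rank of $J(Y')$ modulo $p$. Let $\nu$ be an $\cE$-weight, where $\cE\subseteq\partial$ is a shape containing every member of $\partial$ that does not involve $v$. We claim that
\begin{equation}\label{eq:corank}
\EE\,\nu\,p^{2mh}[h\geq1]\lap p^{-c_{j-1}/C},\qquad\text{and hence}\qquad\EE\,\nu\,p^{2mh}\lap1 .
\end{equation}
Indeed, if $h\geq1$, let $d<j$ be minimal such that the rows of $J$ coming from monomials of degree at most $d$ are dependent. Then $h\leq C\max_{d\leq i<j}r_i\leq Cc_d/\kappa$. By Lemma \ref{lem:lastvariable} and the paragraph following it, we may apply Lemma \ref{lem:modp} to these $Y'$ with $c=c_d/7$. Since $\kappa$ is large and $c_d\geq c_{j-1}$, the claim follows. If $c_{j-1}=\infty$, there are no rows and $h=0$.

\begin{lemma}\label{lem:shrink}
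Let $l$ be an integer with $1\leq l\leq L\leq B^{1/2}$, and let $T'$ be obtained from the model sum $T$ on replacing one size $H_v$ by $H_v/L$. Then
\[
T(\beta)\leq T'(l\beta)+O(B^{-c_{j-1}/C}).
\]
\end{lemma}

\begin{proof}
Take a prime $p\in[\frac12B^{1/2},B^{1/2}]$. By \eqref{eq:corank}, the terms with $h(Y')\geq1$ are covered by the error term. For the other $Y'$, the lattice $\Lambda$ has rank $n-R$. Each variable of type $v$ carries the normalizing factor $H_v^{R-n}$, so the result follows from the last assertion of Lemma \ref{lem:gauss}.
\end{proof}

The relative rank enters through the next lemma. Its proof replaces the equations that involve one type by congruences, again using (ii).

\begin{lemma}\label{lem:prime}
Let $p\in[\frac12B^{1/4},B^{1/4}]$ be prime. For $\rho>0$, put $s(\rho)=\#\{s;\ \rho_{j,s}<\rho\}$. Then, uniformly in $\rho$, we have
\[
T(\bb/p)\lap p^{-\rho/C}
\]
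for all but $O(p^{s(\rho)})$ vectors $\bb\in\FF_p^{r_j}$.
\end{lemma}

\begin{proof}
We take $v=j$ in the notation above. Let $\partial^\circ$ consist of the members of $\partial$ that do not involve $j$, and let $\cE$ be a shape with $\partial^\circ\subseteq\cE\subseteq\partial$. A \emph{mixed $\cE$-weight} is the product of an $\cE$-weight with factors
\[
p^{r_{\deg\sigma}}[\F_\sigma\equiv\ba_\sigma\ (\mathrm{mod}\ p)],
\]
one for each $\sigma$ with type in $\partial\setminus\cE$. Let $\nu$ be such a weight, and let $\Psi=\sum_\yy\xi_\yy(Y')\cdot\yy$ be a phase that is linear in the variables of type $j$.

Fix $Y'$. Let $R_0$ of the $R$ rows of $J$ come from $\cE$, and let $\Lambda_0$ be their integer kernel. Each $\yy$ of type $j$ lies in at most $p^{n-R+h}$ classes modulo $p$, and hence in at most that many cosets of $p\Lambda_0$. Its normalizing factor is $H_j^{R_0-n}p^{R-R_0}$, apart from powers of the other sizes. By Lemma \ref{lem:gauss}, the normalized sum over $\yy$ therefore has modulus at most
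\[
p^h(H_j/p)^{R_0-n}\theta_{\Lambda_0}(p\xi_\yy;H_j/p).
\]
Let $\EE'$ denote the average with $H_j$ replaced by $H_j/p$. Applying Cauchy's inequality in $Y'$, the bound $\theta_{\Lambda_0}(p\xi_\yy;\cdot)\leq\theta_{\Lambda_0}(0;\cdot)$, and \eqref{eq:corank}, we obtain
\begin{equation}\label{eq:mixed}
|\EE\,\nu\,e(\Psi)|^2\leq\EE'(\nu^\flat p^{2mh})\;\EE'(\nu^\flat e(p\Psi))\lap\EE'(\nu^\flat e(p\Psi)).
\end{equation}
Here $\nu^\flat$ is an ordinary $\cE$-weight that does not depend on $\Psi$.

Taking $\Psi=0$, we see that mixed weights have average $\lap1$. They can be completed in the same way as ordinary weights. So Lemma \ref{lem:cauchy} holds for them, with the same proof. Let $W^*_\cE$ be defined like $W_\cE(\bb/p)$, but with mixed $\cE$-weights. Then $T(\bb/p)\leq W^*_\partial$.

Suppose that $\cE\neq\partial^\circ$, and let $\tau$ be a maximal member of $\cE$ that involves $j$. Apply Lemma \ref{lem:cauchy}. For each $\sigma$ of type $\tau$, with $r'=r_{\deg\tau}$, use the identity
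\[
N_\sigma[\F_\sigma=\ba_\sigma]=p^{r'}[\F_\sigma\equiv\ba_\sigma\ (\mathrm{mod}\ p)]\;\frac{N_\sigma}{p^{r'}}\int_{[0,1]^{r'}}e\Big(\frac{\gamma_\sigma\cdot(\F_\sigma-\ba_\sigma)}p\Big)d\gamma_\sigma .
\]
We are led to the integral of $|G(\gamma)|\prod_\sigma(N_\sigma/p^{r'})$, where
\[
G(\gamma)=\EE\,\nu\,e\Big(\frac{\bb\cdot\Phi+\sum\gamma_\sigma\cdot\F_\sigma}p\Big)
\]
and $\nu$ is a mixed $(\cE\setminus\{\tau\})$-weight. On the one hand, $|G(\gamma)|\leq W^*_{\cE\setminus\{\tau\}}$. On the other hand, $\bb\cdot\Phi$ is an integer, so \eqref{eq:mixed} gives
\[
|G(\gamma)|^{1/2}\lap\Big|\EE'\,\nu^\flat e\Big(\sum\gamma_\sigma\cdot\F_\sigma\Big)\Big|^{1/4}.
\]
The numbers $N_\sigma/p^{r'}$ are the normalizing factors that belong to $\EE'$. Thus (ii) for $\cE$ yields
\[
(W^*_\cE)^{2^j}\lap(W^*_{\cE\setminus\{\tau\}})^{1/2}.
\]
We iterate this and apply Lemma \ref{lem:cauchy} once more. The outcome is that
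\begin{equation}\label{eq:allmixed}
T(\bb/p)^C\lap\sup_\nu|\EE\,\nu\,e(\bb\cdot\Phi/p)|,
\end{equation}
where $\nu$ runs over the mixed $\partial^\circ$-weights.

In \eqref{eq:allmixed}, the variables of type $j$ are subject only to congruences, and their Gaussian weights are equidistributed modulo $p$ up to a negligible error. So the sum over $\xx_j$ is negligible unless the rows of $J(Y')$ and the linear form
\begin{equation}\label{eq:toprow}
\bb\cdot\Gamma(\xx_1-\xx_1',\dotsc,\xx_{j-1}-\xx_{j-1}',\,\cdot\,)
\end{equation}
are linearly dependent modulo $p$. In any case, the normalized sum over all variables of type $j$ is $O(p^{mh})$. Let $V'$ be the cone given by the $\F_\sigma$ with type in $\partial^\circ$. Let $t(\bb)$ be the codimension in $V'$ of the locus where this dependence occurs. Then Cauchy's inequality, \eqref{eq:corank} and Lemma \ref{lem:modp} show that the right hand side of \eqref{eq:allmixed} is $\lap p^{-\rho/C}$ whenever $t(\bb)\geq\rho/8$.

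It remains to count the other $\bb$. Consider first a complex vector $\bb\neq\mathbf{0}$, and the system $\F_2,\dotsc,\F_{j-1},\bb\cdot\F_j$. It has a single form of degree $j$, and its invariant $c_j$ is at least $\rk(\bb)-1\geq\kappa-1$. The form \eqref{eq:toprow} is a signed sum of the linear forms $\bb\cdot\F_\sigma$ belonging to distinct squarefree monomials $\sigma$ of degree $j$. Lemma \ref{lem:lastvariable}, applied to this system, therefore gives
\[
t(\bb)\geq(\rk(\bb)-1)/7\geq\rk(\bb)/8 .
\]
So the set $\{\bb;\ t(\bb)<\rho/8\}$ has dimension at most $s(\rho)$ in characteristic zero. It is constructible over $\ZZ$, and only finitely many such sets arise as $\rho$ varies. Hence it has $O(p^{s(\rho)})$ points over $\FF_p$.
\end{proof}

We now apply the last two lemmas along a sequence of primes.

\begin{lemma}\label{lem:large}
For every model sum $T$ and every fixed $k>0$, we have
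\[
\meas\{\beta\in[0,1]^{r_j};\ T(\beta)\geq B^{-k}\}\ll_kB^{Ck/\kappa}(H_1\dotsm H_j)^{-r_j}.
\]
\end{lemma}

\begin{proof}
Let $E$ be the set in question, viewed in $(\RR/\ZZ)^{r_j}$. We may assume that $B$ is large.

The product $T(\beta)\overline{T(\beta')}$ is an average over two disjoint copies of the configuration. Complete its weight to a $\partial$-weight. Then apply Lemma \ref{lem:split}, adding the $l$-th new variable to both copies of the old $\xx_l$. By Lemma \ref{lem:cauchy} and \eqref{eq:homogenize}, we get
\[
(T(\beta)T(\beta'))^{2^j}\lap T_0(\beta-\beta')
\]
for a model sum $T_0$ whose sizes are comparable to those of $T$. With $k'=2^{j+2}k$, it follows that
\begin{equation}\label{eq:differences}
T_0(\beta)\geq B^{-k'}\qquad(\beta\in E-E).
\end{equation}

Put $\rho^*=\rho_{j,r_j}$. By \eqref{eq:monotone} and \eqref{eq:harmonic}, we have $\kappa r_j\leq\rho^*\leq c_{j-1}$. Let $\omega=C_1k'/\rho^*$, where $C_1$ is a large constant depending on $D$ and $m$.

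We define primes $p_i$ and model sums $T_i$ recursively. Let $H$ be the least size in $T_{i-1}$. If $H<B^\omega$, we stop. Otherwise, choose a prime $p_i\in[\frac12H^{1/4},H^{1/4}]$, and obtain $T_i$ by dividing the largest size by $p_i$. The process stops after $I=O_k(1)$ steps.

The sizes always lie between $H$ and $H^m$, where $H$ is the current minimum. For if a step lowers the minimum, then all the new sizes lie between $H^{3/4}$ and $H^{5/4}$. We may therefore apply Lemmas \ref{lem:shrink} and \ref{lem:prime} at every step, with $H$ in place of $B$. We also see that $q:=p_1\dotsm p_I$ satisfies
\begin{equation}\label{eq:q}
q\gg H_1\dotsm H_jB^{-jm\omega}.
\end{equation}
Moreover, for any $P\geq1$,
\begin{equation}\label{eq:smallprimes}
\prod_{i;\ p_i\leq P}p_i\ll P^{4jm},
\end{equation}
since $H\leq16P^4$ when the first such prime is chosen.

Let $G_i=(p_1\dotsm p_i)^{-1}\ZZ^{r_j}/\ZZ^{r_j}$. Suppose that $\beta\in(E-E)\cap G_i$, and write $p_1\dotsm p_{i-1}\beta=\bb/p_i$. If $C_1$ is large enough, the error term in Lemma \ref{lem:shrink} is $O(B^{-2k'})$ at every step. So \eqref{eq:differences} gives
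\[
T_{i-1}(\bb/p_i)\geq\tfrac12B^{-k'}.
\]
Apply Lemma \ref{lem:prime} with $\rho=C_2k'\log B/\log p_i$, for a suitable $C_2=C_2(D,m)$. It shows that there are $O(p_i^{s_i})$ possibilities for $\bb$, where
\[
s_i=\#\{s;\ p_i<B^{C_2k'/\rho_{j,s}}\}.
\]
Thus every coset of $G_i$ contains $O(p_i^{s_i})$ cosets of $G_{i-1}$ that meet $E$. By \eqref{eq:smallprimes} and \eqref{eq:harmonic}, the number of points of $E$ in any coset of $G_I$ is
\[
\ll_k\prod_ip_i^{s_i}\ll\prod_{s=1}^{r_j}B^{4jmC_2k'/\rho_{j,s}}\leq B^{Ck/\kappa}.
\]
Hence $\meas E\ll_kB^{Ck/\kappa}q^{-r_j}$. The lemma now follows from \eqref{eq:q}, because $r_j\omega\leq C_1k'/\kappa$.
\end{proof}

We can now finish the induction. Let $\mu$ be maximal in $\cK$, and suppose that $\cL=\cK\setminus\{\mu\}$ and all shapes of degree less than $j=\deg\mu$ are good. Let $S(\alpha)$ be the average in (ii). By (i) for $\cL$ we have $|S(\alpha)|\lap1$. This proves (ii) if $r_j=0$, so assume that $r_j\geq1$.

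Let $\sigma=\yy_1\dotsm\yy_j$ be a monomial of type $\mu$, repetitions being allowed. Apply Lemma \ref{lem:split}, adding $\xx_l$ to $\yy_l$ for each $l$. By the assumption on $P$, the only part of the new phase that involves all the $\xx_l$ is $\alpha_\sigma\cdot\Gamma(\xx_1,\dotsc,\xx_j)$. Lemma \ref{lem:transfer} then gives
\begin{equation}\label{eq:pointwise}
|S(\alpha)|^C\lap T(\alpha_\sigma),
\end{equation}
where the model sum $T$ does not depend on $\alpha$, $\nu$ or $P$, and has $(H_1\dotsm H_j)^{r_j}\asymp N_\sigma$.

Taking the geometric mean over $\sigma$, we get $|S(\alpha)|^{1/4}\lap\prod_\sigma T(\alpha_\sigma)^{1/C_3}$, with $C_3=C_3(D,m)$. Divide the range of $T$ at the points $B^{-i\epsi}$, $i=1,2,\dotsc$, stopping once $T\leq N_\sigma^{-C_3}$. If $\kappa\geq CC_3$, then Lemma \ref{lem:large} gives $N_\sigma\int T^{1/C_3}\lap1$. This proves (ii).

Finally, the average of any $\cK$-weight is at most $(\prod N_\sigma)\int|S(\alpha)|\,d\alpha$, for a suitable $\nu$ and $P=0$. So (i) follows from (ii) and the bound $|S(\alpha)|\lap1$. This completes the proof of Proposition \ref{prop:heart}.

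\section{Proof of the main results}\label{sec:main}

We assume \eqref{eq:hyp}, and use the configuration with a single variable $\xx$, of label $1$, type $v$ and size $B$. The polynomial $\f_\sigma$ attached to $\sigma=\xx^d$ is then $\f_d(\xx)$. Put $\nu_d(\xx)=B^{dr_d}[\f_d(\xx)=\mathbf{0}]$.

Let $\Omega_d=(\QQ/\ZZ)^{r_d}\times\RR^{r_d}$, with the product of counting measure and Lebesgue measure. For $\zeta=(\ba,\gamma)\in\Omega_d$, let $|\zeta|$ be the larger of $|\gamma|$ and the order of $\ba$. The major arcs $\mathfrak{M}_d(Q)$ consist of the points $\ba+B^{-d}\gamma$ with $|\zeta|\leq Q$.

\begin{lemma}\label{lem:minor}
Suppose that $r_d\geq1$, and put
\[
S(\alpha)=\EE\,\nu_2\dotsm\nu_{d-1}\,e(\alpha\cdot\f_d(\xx)+\zz\cdot\xx).
\]
For every $\delta\in(0,\frac12)$ there is an $\eta>0$ such that, uniformly in $\zz\in\RR^n$,
\[
B^{dr_d}\int_{\alpha\notin\mathfrak{M}_d(B^\delta)}|S(\alpha)|\,d\alpha\ll B^{-\eta}.
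\]
\end{lemma}

\begin{proof}
We use Proposition \ref{prop:heart}(ii) and \eqref{eq:pointwise} for the shape $\{v,v^2,\dotsc,v^d\}$. In view of these, it suffices to show that $T(\alpha)\geq B^{-k}$ implies $\alpha\in\mathfrak{M}_d(B^\delta)$, provided $k>0$ is small and $B$ is large.

Put $L=B^{(2r_d+2)k}$, and take $k$ so small that $L\leq B^\delta$. Lemma \ref{lem:shrink} gives $T'(l\alpha)\geq\frac12B^{-k}$ for $1\leq l\leq L$. The gradient of $T'$ is $\lap B^d/L$. Hence $T'\geq B^{-2k}$ on the cubes of side $LB^{-d-2k}$ centred at the points $l\alpha$. By Lemma \ref{lem:large}, the union of these cubes has measure $O(B^k(LB^{-d})^{r_d})$. The sum of their measures is $\gg B^{2k}(LB^{-d})^{r_d}$, so two of them meet. Thus there is an integer $1\leq q\leq L$ such that $q\alpha$ lies within $LB^{-d}$ of $\ZZ^{r_d}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
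We apply the circle method one degree at a time. For $\xi=(\ba_i,\gamma_i)_{i>d}\in\Omega_{d+1}\times\dotsb\times\Omega_D$, let $|\xi|$ be the maximum of $1$ and the numbers $|(\ba_i,\gamma_i)|$. Put
\[
\phi_\xi(\xx)=e\Big(\sum_{i>d}(\ba_i+B^{-i}\gamma_i)\cdot\f_i(\xx)\Big),\qquad E_d(\xi;B)=B^{-n}\sum_{\xx\in\ZZ^n\cap[-B,B]^n}\nu_2\dotsm\nu_d\,\phi_\xi .
\]
We claim that for each $1\leq d\leq D$ there are $K,\eta>0$ and a function $L_d$ such that
\begin{equation}\label{eq:Ed}
E_d(\xi;B)=L_d(\xi)+O(|\xi|^KB^{-\eta}).
\end{equation}
For $d=D$ this is \eqref{eq:HL}, with $\mathfrak{c}=L_D$.

For $d=1$, we split the sum into residue classes and compare with an integral. This gives \eqref{eq:Ed} with
\begin{equation}\label{eq:L1}
L_1(\xi)=\int_{[-1,1]^n}e\Big(\sum_i\gamma_i\cdot\F_i\Big)\prod_p\int_{\ZZ_p^n}e\Big(\sum_i\ba_{i,p}\cdot\f_i\Big),
\end{equation}
where $\ba_{i,p}$ is the $p$-primary part of $\ba_i$.

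Assume the claim for $d-1$. We may suppose that $r_d\geq1$. The function on $\ZZ^n$ that equals $\phi_\xi(\xx)/w(\xx/B)$ on $[-B,B]^n$ and vanishes elsewhere is a product of three factors: a periodic function, a smooth compactly supported function of $\xx/B$, and the indicator function of a box. It is therefore a superposition of linear phases $e(\zz\cdot\xx)$, of total mass $\ll|\xi|^{O(1)}(\log B)^n$.

Let $Q=B^\delta$. For large $B$, the map $\zeta\mapsto\ba+B^{-d}\gamma$ is injective on $|\zeta|\leq2Q$. So Lemma \ref{lem:minor} shows that both
\[
E_d(\xi;B)-\int_{|\zeta|\leq Q}E_{d-1}(\zeta,\xi;B)\,d\zeta\qquad\text{and}\qquad\int_{Q<|\zeta|\leq2Q}|E_{d-1}(\zeta,\xi;B)|\,d\zeta
\]
are $\ll|\xi|^{O(1)}B^{-\eta'}$ for some $\eta'>0$. If $\delta$ is small enough, the induction hypothesis allows us to replace $E_{d-1}$ by $L_{d-1}$ in both integrals, after decreasing $\eta'$. The second estimate then involves $B$ only through $Q=B^\delta$, and we may sum it over dyadic values of $Q$. Thus
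\begin{equation}\label{eq:Ld}
L_d(\xi):=\int_{\Omega_d}L_{d-1}(\zeta,\xi)\,d\zeta
\end{equation}
converges absolutely, with a power saving in the tail. This proves \eqref{eq:Ed}.

Suppose now that $\f$ has a non-singular zero in each $\ZZ_p^n$, and that the leading forms have a non-singular real zero. By scaling, we may place the latter in $(-1,1)^n$. We show by induction that $L_d(\xi)$ is the absolutely convergent product of the iterated limits
\begin{align*}
L_{d,\infty}(\xi)&=\lim_{M_d\to\infty}\dotsb\lim_{M_2\to\infty}\int_{[-1,1]^n}e\Big(\sum_{i>d}\gamma_i\cdot\F_i\Big)\prod_{i\leq d}M_i^{r_i}w(M_i\F_i),\\
L_{d,p}(\xi)&=\lim_{k_d\to\infty}\dotsb\lim_{k_2\to\infty}\int_{\ZZ_p^n}e\Big(\sum_{i>d}\ba_{i,p}\cdot\f_i\Big)\prod_{i\leq d}p^{k_ir_i}[p^{k_i}\mid\f_i].
\end{align*}
Whenever these limits exist, they are positive at $\xi=0$, by the implicit function theorem and Hensel's lemma. Moreover $L_{d,\infty}$ is then continuous, since the domain of integration is bounded.

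The case $d=1$ is \eqref{eq:L1}. Assume the factorization for $d-1$. As each factor is non-zero near $\xi=0$, the absolute convergence of \eqref{eq:Ld} implies that of the integral over $\gamma_d$ of the real factor, and that of the sum over $\ba_d$ of the product of the $p$-adic factors. In particular, each local sum converges absolutely.

We evaluate the real integral by inserting $w(\gamma_d/M_d)$ and using dominated convergence. We evaluate the sum at $p$ by first restricting to $p^{k_d}\ba_d=\mathbf{0}$. This shows that the limits $L_{d,\infty}$ and $L_{d,p}$ exist, and that they equal the local integral and the local sums. Furthermore,
\[
\sum_p|L_{d,p}(0)-L_{d-1,p}(0)|\ll\sum_{\ba_d}\prod_p|L_{d-1,p}((\ba_d,0),0)|<\infty .
\]
So the new product converges absolutely, and it equals $L_d(\xi)$ by \eqref{eq:Ld}. For $d=D$ we conclude that $\mathfrak{c}$ is the product of the local densities $L_{D,\infty}$ and $L_{D,p}$, and that it is positive.
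\end{proof}

As we observed after \eqref{eq:monotone}, this also proves Theorem \ref{thm:tower}.

\begin{proof}[Proof of Theorem \ref{thm:same}]
Here $X_{D-1}=\Aff^n$, and $\rk(\bb)$ is the codimension of the locus where $\nabla(\bb\cdot\F_D)$ vanishes. We use a theorem of Kazhdan, Lampert and Polishchuk \cite{KLP}. It states that if the gradient of a complex form $G$ of degree $D$ vanishes on a set of codimension $\rho$, then $G$ is a sum of at most $(D-1)\rho$ products of two forms of positive degree. To see this, note that $G$ lies in the square of the ideal of that set at a smooth point $\zz$, and take the terms of degree $D$ in the expansion of $G(\zz+\xx)$.

We combine this with a tangent space argument of the kind used in \cite{AKZ,CM}. Put $\rho=\rho_{D,s}$, and let $Z$ be an irreducible component of $\{\bb;\ \rk(\bb)\leq\rho\}$ of dimension at least $s$. For some choice of degrees, the variety of tuples $(\bb,(G_i,G_i')_i)$ with $\bb\in Z$ and
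\[
\bb\cdot\F_D=\sum_{i\leq(D-1)\rho}G_iG_i'
\]
dominates $Z$. By generic smoothness, there is a point at which its tangent space maps onto that of $Z$. Differentiating the identity there, we find that $\mathbf{t}\cdot\F_D$ lies in the ideal generated by the $G_i$ and $G_i'$, for every tangent vector $\mathbf{t}$ of $Z$.

The hypothesis now gives $2(D-1)\rho_{D,s}>\kappa's(\log3s)^2$. Since $\sum_ss^{-1}(\log3s)^{-2}$ converges, \eqref{eq:hyp} holds when $\kappa'$ is large enough in terms of $D$.
\end{proof}

\section{Concluding remarks}

Our results settle the dependence on the number of equations, up to the factors indicated in the introduction. They do not improve the dependence on the degree. The constant $\kappa(D)$ is effective, but the induction in Section \ref{sec:heart} makes it far larger than the exponential constants of \cite{Birch,BHB,Marmon}. Over function fields, quadratically many variables are now known to suffice for one non-singular form \cite{HL}, and nothing of that kind is proved here. Also, our implied constants depend on $\f$, whereas the bounds of \cite{Marmon} depend only logarithmically on its height.

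It would be desirable to have a version of Theorem \ref{thm:same} for differing degrees, in which forms of bounded relative rank are allowed at every level. The obstacle is geometric: the proof of Lemma \ref{lem:frames} loses $Cr_d$ in codimension at degree $d$, and our relative rank never exceeds $c_{d-1}$. Such a version, together with a matching theory of $p$-adic solubility, would be a natural route to solving $r$ arbitrary forms of bounded degree over a totally imaginary field in $r^{1+\epsi}$ variables. For rational cubic forms, Dietmann and Wooley \cite{DW} have recently reached $30r^2+1$ variables, by a reduction to semistable systems that is related in spirit to the hypothesis of Theorem \ref{thm:same}.

\end{document}
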